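\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{NN}[thm]{}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\id}{\mathrm{id}}
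\newcommand{\CA}{$C^*$-algebra}

\title{Short proofs of the isomorphism and range theorems for
$C^*$-algebras with generalized tracial rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The isomorphism theorem and the range theorem of Gong, Lin and Niu are
given short proofs. The isomorphism theorem is obtained for all finite
unital separable simple amenable $\cZ$-stable \CA s satisfying the UCT.
The argument does without total $K$-theory, algebraic $K_1$, complemented
partitions of unity and the Elliott--Kucerovsky theorem. The only
uniqueness theorem taken from $KK$-theory is the stable one of Dadarlat
and Eilers.
\end{abstract}

\noindent\textbf{\textit{Mathematics Subject Classification:}} 46L35, 46L80.\\
\textbf{\textit{Keywords:}} Elliott invariant, trace-kernel extension.

\section{Introduction}

A simple amenable \CA\ carries two kinds of computable data, its
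$K$-groups and its traces. Elliott's program asks when these determine the
algebra, and which values they can take. For AF-algebras the answers were
given by Elliott and by Effros, Handelman and Shen. The range problem was
later solved for inductive limits of subhomogeneous algebras by Elliott
\cite{Ell}, and Lin's tracial approximation made it possible to classify
algebras which are not presented as inductive limits.

Gong, Lin and Niu \cite{GLN} joined these two developments by introducing
the class $\mathcal B_0$ of unital simple \CA s which are tracially
approximated by Elliott--Thomsen algebras with trivial $K_1$. Their paper
has two main results. The isomorphism theorem \cite[Theorem 21.10]{GLN}
classifies, by the Elliott invariant, the algebras $A\otimes U$ where
$A\in\mathcal B_0$ is separable, amenable and satisfies the UCT, and $U$
is a UHF-algebra of infinite type. The range theorem
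\cite[Theorem 13.50]{GLN} realizes every weakly unperforated invariant by
a $\cZ$-stable algebra $A$ with $A\otimes U\in\mathcal B_0$ for all such $U$.

A second route to classification was opened by Schafhauser
\cite{Sch1,Sch2}, following work of Matui and Sato \cite{MS}. One first
classifies maps into a tracial sequence algebra $B^\infty$, and then
studies their lifts to the norm sequence algebra $B_\infty$. Carri\'on,
Gabe, Schafhauser, Tikuisis and White \cite{CGSTW} carried this out for
$\cZ$-stable algebras, and theirs is the simplest earlier proof of the
isomorphism theorem known to us. It has three substantial components. Maps
into $B^\infty$ are classified by means of complemented partitions of
unity \cite{CETWW,CETW}. Lifts are classified by means of separable
stability, the corona factorization property, the Elliott--Kucerovsky
theorem \cite{EK} and a $KK$-uniqueness theorem without stabilization (now
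available in full generality \cite{Sz}; see also \cite{HW}). Finally, the
group which classifies the lifts is computed in terms of total $K$-theory
and Hausdorffized algebraic $K_1$.

We keep the passage from $B^\infty$ to $B_\infty$ and replace each of the
three components by a direct argument.

First, a copy of the hyperfinite II$_1$ factor commuting with the given
data makes the tracial problems convex, so that the Hahn--Banach theorem
solves them. It also smooths out spectral measures, which gives exact
projections and logarithms in the tracial completion of $B$.

Second, every countably generated Hilbert module with a left action of the
domain embeds \emph{exactly} into the kernel of $B_\infty\to B^\infty$.
The auxiliary summands which occur in the definition of $\Ext$ and in the
stable uniqueness theorem can therefore be mapped into $B_\infty$, and
need not be removed.

Third, we never compute the group which classifies the lifts. To turn a
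lift into a homomorphism to $B$, one only needs its class to be unchanged
when sequences are reindexed. We take the class from a homotopy pullback
made of constant sequences, where this is automatic.

The outcome is Theorem \ref{iso}, which contains the isomorphism theorem
of \cite{GLN} (Corollary \ref{gln}). We also prove the range theorem
(Theorem \ref{range}). In \cite{Ell} and \cite{GLN} a non-simple inductive
limit is built first and modified afterwards. Here each building block is
chosen together with the map into it, and one construction gives
simplicity, the traces and the tracial approximation.

The theorems are known, and several of our steps adapt known ideas. The
Hahn--Banach method comes from \cite{Oz,TC}. Our construction of
projections is a continuous form of \cite[Lemma 2.4]{CETWW}. Results of
the kind proved in Section 3 are obtained in \cite{CETW,TC,ET} from
complemented partitions of unity. The use of pure states in Lemma
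\ref{cp} follows Kirchberg's method, as in \cite{EK,MS}, and the passage
to a corner of $M_2(B)$ is taken from \cite{Sch1,Sch2}. Theorem
\ref{rigid} is due to Schafhauser \cite{Sch3}, and our proof of it is a
variant of his. Tracially compatible $KK$-classes, and the action of
reindexing on Kasparov groups, also occur in the recent work \cite{Act} on
group actions, over which we claim no priority. The building blocks of
Section 6, and the rotation used at the end of that section, are modelled
on \cite{Ell} and \cite[Section 13]{GLN}. No result of \cite{GLN} or
\cite{CGSTW} is used. We do not recover the classification of all
embeddings up to approximate unitary equivalence given in \cite{CGSTW}.

Section 2 fixes notation and states the results we quote. Section 3 treats
the tracial completion. Section 4 embeds Hilbert modules into the
trace-kernel ideal, and Section 5 deduces uniqueness and existence
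theorems for lifts. Section 6, which is independent of Sections 3--5,
determines the range of the invariant. Section 7 constructs homomorphisms,
and Section 8 proves the isomorphism theorem.

\section{Notation and Preliminaries}

\begin{df}
For a unital \CA\ $A$, let $T(A)$ be the simplex of tracial states,
$\Aff(T(A))$ the space of continuous real affine functions on it, and
$\rho_A:K_0(A)\to\Aff(T(A))$ the pairing. The Elliott invariant is
\[
\Ell(A)=(K_0(A),K_0(A)_+,[1_A],K_1(A),T(A),\rho_A).
\]
A homomorphism $\Ell(A)\to\Ell(B)$ consists of group homomorphisms
$\kappa_i:K_i(A)\to K_i(B)$, with $\kappa_0$ preserving the order and the
unit, and a continuous affine map $\gamma:T(B)\to T(A)$, such that
$\rho_B(\kappa_0(x))=\rho_A(x)\circ\gamma$. We write
$\Ad u(x)=uxu^*$.

Recall that every element of $\Aff(T(A))$ has the form
$\tau\mapsto\tau(a)$ with $a=a^*\in A$. The states of $\Aff(T(A))$ are the
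point evaluations, and they span its dual.
\end{df}

\begin{df}
The Jiang--Su algebra $\cZ$ \cite{JS} is a unital simple infinite
dimensional inductive limit of subhomogeneous algebras. It has a unique
trace, $\C\to\cZ$ is a $KK$-equivalence, $\cZ\cong\cZ^{\otimes\infty}$,
and $U\otimes\cZ\cong U$ for every infinite dimensional UHF-algebra $U$.

Denote by $\cS$ the class of unital separable simple amenable \CA s $B$
with $B\cong B\otimes\cZ$ and $T(B)\neq\emptyset$. It is closed under
passing to matrix algebras.
\end{df}

\begin{df}[\cite{GLN}]\label{B0}
The class $\mathcal C_0$ consists of those algebras
\[
\{(a,f)\in F\oplus C([0,1],F'):f(0)=\beta_0(a),\ f(1)=\beta_1(a)\}
\]
which have trivial $K_1$, where $\beta_0,\beta_1:F\to F'$ are unital
homomorphisms of finite dimensional \CA s. A unital simple \CA\ $A$ is in
$\mathcal B_0$ if, for every finite $\cF\subset A$, $\ep>0$ and
$b\in A_+\setminus\{0\}$, there is a subalgebra $C\in\mathcal C_0$ with
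unit $p\ne0$ such that $1-p\lesssim b$ (Cuntz subequivalence) and
\[
\|px-xp\|<\ep,\qquad \operatorname{dist}(pxp,C)<\ep\qquad(x\in\cF).
\]
\end{df}

\begin{NN}\label{quoted}
We quote the following results.

(a) (R{\o}rdam \cite{Ror}.) If $B\in\cS$, then $B$ has stable rank one,
and $a\lesssim b$ whenever $a,b\in M_n(B)_+$ and $d_\tau(a)<d_\tau(b)$ for
all $\tau\in T(B)$, where $d_\tau(a)=\lim_k\tau(a^{1/k})$. In particular,
projections with the same $K_0$-class are equivalent, and
$K_0(B)_+\setminus\{0\}$ consists of the $x$ with $\rho_B(x)$ strictly
positive.

(b) (Connes \cite{Con}.) If $A$ is unital, separable and amenable, then
$\pi_\sigma(A)''$ is hyperfinite for each $\sigma\in T(A)$. We use two
standard consequences. Every $\sigma\in T(A)$ is induced by a unital
homomorphism to the hyperfinite II$_1$ factor $R$. If $W$ is a von Neumann
algebra with a faithful normal tracial state $\tau$, then unital
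homomorphisms $A\to W$ which agree under the center-valued trace are
approximately unitarily equivalent in $\|x\|_{2,\tau}=\tau(x^*x)^{1/2}$.

(c) (Excision \cite[Proposition 2.2]{AAP}.) If $\omega$ is a pure state of
a unital \CA\ $S$, $\cF\subset S$ is finite and $\delta>0$, then there is
a positive contraction $f\in S$ with $\omega(f)=1$ and
$\|fsf-\omega(s)f^2\|<\delta$ for $s\in\cF$.

(d) (Elliott's intertwining \cite[Proposition 2.3.5]{Rbook}.) Let
$A\subset B$ be separable \CA s with $B$ unital. Suppose that there are
unitaries $w_n\in B$ with $\|w_na-aw_n\|\to0$ and
$\operatorname{dist}(w_n^*bw_n,A)\to0$ for all $a\in A$ and $b\in B$. Then
the inclusion is approximately unitarily equivalent to an isomorphism.

(e) (\cite{EHS,Btr}.) Let $\Delta$ be a non-empty metrizable Choquet
simplex and let $H\subset\Aff(\Delta)$ be a countable dense subgroup
containing $1$. Then there is a unital simple infinite dimensional
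AF-algebra $F$ with $T(F)=\Delta$ such that $\rho_F$ is an isomorphism of
$K_0(F)$ onto $H$.
\end{NN}

\begin{NN}\label{kk}
Let $A$ be separable and amenable. For any \CA\ $E$, we define $KK(A,E)$
as the inductive limit over the separable subalgebras of $E$. We write
$\ell^2(I)$ for the standard Hilbert $I$-module, and $\cL$ and $\cK$ for
adjointable and compact operators. For (a)--(d) below, see
\cite{Bla,RS}.

(a) The functor $KK(A,-)$ is homotopy invariant and stable, and has a
natural six-term exact sequence for every extension. (An extension is the
directed union of its separable subextensions.)

(b) Homomorphisms $\phi,\psi:A\to E$ which agree modulo an ideal $I$
define a class $[\phi,\psi]\in KK(A,I)$. It is natural in $A$ and in
$(E,I)$, is additive under direct sums, vanishes if $\phi=\psi$, and maps
to $[\phi]-[\psi]\in KK(A,E)$. For separable $I$, every element of
$KK(A,I)=KK(A,\cK(\ell^2(I)))$ is the class of such a pair of
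homomorphisms to $\cL(\ell^2(I))$.

(c) Let $0\to I\to P\to A\to0$ be a separable extension. Its class in
$\Ext(A,I)=KK^1(A,I)$ is the boundary of $[\id_A]$, and so vanishes if
$[\id_A]$ comes from $KK(A,P)$. Vanishing means that there are
homomorphisms $\sigma:A\to\cL(\ell^2(I))$ and
$\Phi:A\to\cL(I\oplus\ell^2(I))$ such that $\Phi(a)-(s\oplus\sigma(a))$ is
compact whenever $s\in P$ lifts $a$. Here $s$ acts on $I$ by left
multiplication.

(d) The algebra $A$ satisfies the UCT if, for all separable $E$, the
natural sequence
\[
0\to\Ext(K_*(A),K_{*+1}(E))\to KK(A,E)\to\Hom(K_*(A),K_*(E))\to0
\]
is exact. A homomorphism between two such algebras which is bijective on
$K_*$ is a $KK$-equivalence.

(e) (Stable uniqueness \cite[Theorem 3.8]{DE}.) If $I$ is separable and
$[\phi,\psi]=0$ in (b), then there are a homomorphism
$\sigma:A\to\cL(\ell^2(I))$ and unitaries $u_n\in1+\cK(I\oplus\ell^2(I))$
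such that $u_n(\phi(a)\oplus\sigma(a))u_n^*\to\psi(a)\oplus\sigma(a)$ in
norm for all $a\in A$.
\end{NN}

\begin{df}\label{seq}
Let $B\in\cS$. Put $W_\tau=\pi_\tau(B)''$ and
$\|x\|_2=\sup_{\tau\in T(B)}\|x\|_{2,\tau}$. The \emph{tracial completion}
$\overline B\subset\prod_\tau W_\tau$ consists of the $\|\cdot\|_2$-limits
of bounded sequences in $B$. It is a \CA\ whose unit ball is
$\|\cdot\|_2$-complete \cite{Oz}. Each $\tau\in T(B)$ extends to
$\overline B$, and $\tau\mapsto\tau(x)$ is continuous and affine for
$x\in\overline B$.

Let $B_\infty=\ell^\infty(B)/c_0(B)$, and let $J=J_B$ be the ideal given
by the sequences with $\|b_n\|_2\to0$. The \emph{trace-kernel extension} is
\[
0\longrightarrow J\longrightarrow B_\infty\stackrel{q}{\longrightarrow}
B^\infty\longrightarrow0.
\]
Bounded sequences in $\overline B$ also represent elements of $B^\infty$.
We regard $B\subset B_\infty$ and $\overline B\subset B^\infty$ as
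constant sequences. A map $r:\N\to\N$ with $r(n)\to\infty$ defines a
\emph{reindexing} $r^*(x_n)=(x_{r(n)})$ of both $B_\infty$ and $B^\infty$,
which fixes the constants. Unitaries of $B_\infty$ lift to sequences of
unitaries.

We often use the \emph{diagonal argument}. Consider countably many
$*$-polynomial equations with coefficients in $B_\infty$, each required to
hold in $B_\infty$ or modulo $J$, in countably many unknowns from
prescribed balls of $B_\infty$. If every finite subsystem has arbitrarily
good approximate solutions, then the system has an exact solution. One
obtains it by splicing together representing sequences.
\end{df}

The next lemma is a form of \cite[Theorem 4.3]{Gabe}, which goes back to
Kirchberg and Phillips.

\begin{lem}\label{reindex}
Let $A$ be separable and let $\phi$ be a homomorphism from $A$ to
$B_\infty$ (respectively, $B^\infty$). Suppose that every $r^*\circ\phi$
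is conjugate to $\phi$ by a sequence of unitaries of $B$ (respectively,
$\overline B$). Then $\phi$ is conjugate, by such a sequence, to a
homomorphism into $B$ (respectively, $\overline B$).
\end{lem}

\begin{proof}
Write $|\cdot|$ for $\|\cdot\|$ (respectively, $\|\cdot\|_2$), and let
$(\phi_n(a))$ represent $\phi(a)$. Given a finite set $\cF$ and $\ep>0$,
call $(n,m)$ good if $|v\phi_m(a)v^*-\phi_n(a)|<\ep$ on $\cF$ for some
unitary $v$. All pairs with $n$ and $m$ large are good. Otherwise there
would be bad pairs $(n_j,m_j)$ with $n_j$ strictly increasing and
$m_j\to\infty$, and the hypothesis would fail for the map $r$ which sends
$n_j$ to $m_j$ and fixes all other integers.

Take increasing finite sets $\cF_j$ with dense union. There are then
$n_1<n_2<\cdots$ and unitaries $v_j$ with
$|v_j\phi_{n_{j+1}}(a)v_j^*-\phi_{n_j}(a)|<2^{-j}$ on $\cF_j$. The
sequence $\Ad(v_1\cdots v_{j-1})(\phi_{n_j}(a))$ converges for
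$a\in\bigcup_j\cF_j$. Hence a conjugate of a reindexing of $\phi$ takes
values in the constants. Apply the hypothesis once more.
\end{proof}

\section{Maps to the tracial completion}

\begin{NN}\label{tower}
Let $B\in\cS$, and write $B=B_0\otimes\cZ\otimes\cZ\otimes\cdots$ with
$B_0\in\cS$. Put $B_k=B_0\otimes\cZ^{\otimes k}$. Restriction identifies
$T(B)$ with $T(B_k)$, so $\overline B_k\subset\overline B$. The $k$-th
copy of $\cZ$ completes to a copy $R_k\subset\overline B_k$ of $R$, and
\begin{equation}\label{indep}
xy=yx,\quad\tau(xy)=\tau(x)\tau(y)\qquad
(x\in\overline B_k,\ y\in R_{k+1},\ \tau\in T(B)).
\end{equation}

Suppose that $x\in\overline B_k$ is normal and that its spectral measure
has no atoms, for every $\tau\in T(B)$. If $f$ is a bounded function on
the spectrum with finitely many discontinuities, then $f(x)$, computed in
$\prod_\tau W_\tau$, lies in $\overline B_k$. Indeed, let continuous
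functions $0\le g_n\le1$ decrease to the indicator function of the set of
discontinuities. Then $f(1-g_n)$ is continuous, and $\|g_n(x)\|_2\to0$ by
Dini's theorem.

By \eqref{indep}, this applies to two kinds of elements of
$\overline B_{k+1}$. One is $b+t$, where $b=b^*\in\overline B_k$ and
$t=t^*\in R_{k+1}$ is uniformly distributed on an interval. The other is
$uw$, where $u\in\overline B_k$ is a unitary and $w\in R_{k+1}$ is a
unitary with Haar distribution. Note that $uw$ has Haar distribution for
every trace.

We say that $\theta:A\to B^\infty$ \emph{induces} $\gamma:T(B)\to T(A)$ if
$\sup_\tau|\tau(x_n)-\gamma(\tau)(a)|\to0$ whenever $(x_n)$ represents
$\theta(a)$. In the next two statements $A$ is unital, separable and
amenable, and $\gamma$ is continuous and affine.
\end{NN}

\begin{lem}\label{tuniq}
Any two unital homomorphisms $\theta,\theta':A\to B^\infty$ inducing
$\gamma$ are conjugate by a sequence of unitaries of
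$\bigcup_k\overline B_k$.
\end{lem}

\begin{proof}
Represent $\theta(a)$ and $\theta'(a)$ by sequences $(x_{a,n})$ and
$(y_{a,n})$ in $\bigcup_kB_k$. Fix a finite set $\cF\subset A$. For a
unitary $u\in\bigcup_k\overline B_k$, define $f_{n,u}\in\Aff(T(B))$ by
\[
f_{n,u}(\tau)=\sum_{a\in\cF}\|ux_{a,n}-y_{a,n}u\|_{2,\tau}^2,
\qquad\text{and put}\qquad\delta_n=\inf_u\max_\tau f_{n,u}(\tau).
\]
Since $A$ is separable, it suffices to show that $\delta_n\to0$.

For fixed $n$, the functions $f_{n,u}$ form a convex set. Indeed, if
$p\in R_k$ is a projection of trace $s$ and $k$ is large, then
$w=pu+(1-p)v$ is a unitary, and $f_{n,w}=sf_{n,u}+(1-s)f_{n,v}$ by
\eqref{indep}. Separate this set from the open convex set
$\{f:\max f<\delta_n\}$. The separating functional is positive, so we
obtain $\tau_n\in T(B)$ with $f_{n,u}(\tau_n)\ge\delta_n$ for all $u$.

Let $W$ be the tracial ultraproduct of the $(W_{\tau_n},\tau_n)$ along a
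free ultrafilter $\omega$. By Dixmier's averaging theorem, its
center-valued trace is computed coordinatewise. The center-valued trace of
$b\in B$ in $W_{\tau_n}$ has norm at most $\sup_\tau|\tau(b)|$. Hence the
maps $A\to W$ given by $\theta$ and $\theta'$ agree under the
center-valued trace, and they are approximately unitarily equivalent by
\ref{quoted}(b). Each unitary of $W$ has the form $e^{ih}$, so by
Kaplansky's theorem it is represented by unitaries of $\bigcup_kB_k$.
Therefore $\lim_\omega\delta_n=0$. As $\omega$ was arbitrary,
$\delta_n\to0$.
\end{proof}

\begin{thm}\label{texist}
There is a unital homomorphism $\theta:A\to\overline B$ with
$\tau\circ\theta=\gamma(\tau)$ for all $\tau\in T(B)$.
\end{thm}

\begin{proof}
Fix a finite set $\cF$ of self-adjoint elements of $A$. A unital
homomorphism $\theta$ from $A$ to some $\overline B_k$ gives the element
$(\tau\mapsto\tau(\theta(a)))_{a\in\cF}$ of $\Aff(T(B))^{\cF}$. These
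elements form a convex set, as one sees from $p\theta+(1-p)\theta'$. We
claim that its norm closure contains
$(\tau\mapsto\gamma(\tau)(a))_{a\in\cF}$. By the Hahn--Banach theorem, it
is enough to approximate at finitely many traces $\tau_1,\dots,\tau_m$.

Let $\tau$ be their average. On $\pi_\tau(B_0)''$ we have
$\tau_j=\tau(h_j\,\cdot\,)$ with $h_j$ central, positive and bounded.
Choose non-zero central projections $z_1,\dots,z_n$ with sum $1$, on each
of which every $h_j$ is nearly scalar. Put
$\sigma_i=\tau(z_i\,\cdot\,)/\tau(z_i)\in T(B_0)=T(B)$. Then
$\sum_i\tau_j(z_i)\sigma_i$ is as close to $\tau_j$ in norm as we wish.
Hence $\sum_i\tau_j(z_i)\gamma(\sigma_i)$ is close to $\gamma(\tau_j)$ on
$\cF$.

Choose $b\in B_0$ with $1\le b\le n$ which is close to $\sum_iiz_i$ in
$\|\cdot\|_{2,\tau}$. Let $t\in R_1$ be uniformly distributed on
$[-\frac14,\frac14]$, and let $p_i\in\overline B_1$ be the spectral
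projection of $b+t$ for $[i-\frac12,i+\frac12)$. Then $\sum_ip_i=1$, and
$\tau_j(p_i)$ is close to $\tau_j(z_i)$. By \ref{quoted}(b), there are
unital homomorphisms $\theta_i:A\to R_2$ with trace $\gamma(\sigma_i)$.
The homomorphism $\theta=\sum_ip_i\theta_i$ satisfies
$\tau_j\circ\theta=\sum_i\tau_j(p_i)\gamma(\sigma_i)$. This proves the claim.

The claim yields a unital homomorphism $A\to B^\infty$ inducing $\gamma$.
Its reindexings also induce $\gamma$, so Lemmas \ref{tuniq} and
\ref{reindex} finish the proof.
\end{proof}

\begin{prop}\label{KN}
Let $N\supset B$ be the norm closure of $\bigcup_k\overline B_k$ in
$\overline B$. Then $K_1(N)=0$, and evaluation on traces gives an
isomorphism $K_0(N)\cong\Aff(T(B))$. If $A$ is separable, amenable and
satisfies the UCT, then an element of $KK(A,N)$ is determined by the map
$K_0(A)\to\Aff(T(B))$ it induces.
\end{prop}

\begin{proof}
We have $K_*(N)=\varinjlim K_*(\overline B_k)$. Since $B$ may be replaced
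by $M_n(B)$, it suffices to consider unitaries and projections in
$\overline B_k$.

Let $u\in\overline B_k$ be a unitary and $w\in R_{k+1}$ a Haar unitary. By
\ref{tower}, $u=e^{i\arg(uw)}e^{-i\arg(w)}$ is a product of exponentials
in $\overline B_{k+1}$. Thus $K_1(N)=0$.

Let $b\in B_0$ be a positive contraction and let $t\in R_1$ be uniformly
distributed on $[0,1]$. The projection $p=1_{(0,\infty)}(b-t)$ satisfies
$\tau(p)=\tau(b)$ for all $\tau$. Thus $K_0(N)\to\Aff(T(B))$ is onto.

Next let $p,p'\in\overline B_k$ be projections with the same traces, and
let $\ep>0$. Lemma \ref{tuniq}, for $\C^2$ and $B_k$, gives a unitary
$u\in\overline B_k$ with $\|upu^*-p'\|_2^2<\ep$. Let $t\in R_{k+1}$ be
uniformly distributed on $[\frac12,1]$, and put
\[
y=p'up,\qquad e=1_{(0,\infty)}(y^*y-t),\qquad
v=y\max(y^*y,\tfrac12)^{-1/2}e\in\overline B_{k+1}.
\]
Then $v^*v=e\le p$ and $vv^*\le p'$. Moreover
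$\tau(e)=\tau((2y^*y-p)_+)$, so
\[
\tau(p-e)\le2\tau(p-y^*y)=\|upu^*-p'\|_{2,\tau}^2<\ep.
\]
Repeat this with $p-v^*v$ and $p'-vv^*$, and so on, with $\ep\to0$. The
sum of the resulting partial isometries converges in $\|\cdot\|_2$. We
conclude that projections of $\overline B_0$ with the same traces are
equivalent in $\overline B$. Since
$B_{k+1}\cong B_k\otimes\cZ^{\otimes\infty}$, this conclusion also applies
to $B_k\subset B_{k+1}$ in place of $B_0\subset B$. Thus
$K_0(N)\to\Aff(T(B))$ is injective.

By continuity of $K$-theory, every separable subalgebra of $N$ lies in a
separable subalgebra $N_0$ such that $K_1(N_0)=0$ and $K_0(N_0)$ embeds as
a divisible subgroup of $K_0(N)$. For such $N_0$ the $\Ext$ term in
\ref{kk}(d) vanishes, and the last assertion follows.
\end{proof}

\begin{lem}\label{comm}
Let $A\subset B$ be a $C^*$-subalgebra, and let $u\in B^\infty\cap A'$ be
represented by unitaries $u_n\in\bigcup_k\overline B_k$. Then $u$ lifts to
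a unitary of $B_\infty\cap A'$.
\end{lem}

\begin{proof}
Choose $k_n\ge n$ with $u_n\in\overline B_{k_n}$, and Haar unitaries
$w_n\in R_{k_n+1}$. Then $w=(w_n)$ and $uw$ commute with $A$. For a
continuous function $g$ on the circle,
\[
\|\arg(u_nw_n)-g(u_nw_n)\|_2=\|\arg-g\|_{L^2}\qquad\text{for all }n.
\]
Hence $h=(\arg(u_nw_n))$ commutes with $A$. So does $h'=(\arg(w_n))$, and
$u=e^{ih}e^{-ih'}$.

It remains to lift $h$ and $h'$ to self-adjoint elements of
$B_\infty\cap A'$, as in \cite{KR}. Let $x=x^*$ lift $h$, and let $e$ run
through a quasicentral approximate unit of $J$. The elements $(1-e)x(1-e)$
lift $h$ and asymptotically commute with $A$. The diagonal argument gives
the required lift, and $h'$ is treated in the same way.
\end{proof}

\section{Hilbert modules in the trace-kernel ideal}

\begin{NN}\label{standing}
In this section and the next, $B\in\cS$ and $A\subset B^\infty$ is a
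separable amenable $C^*$-subalgebra. We assume that $1\notin A$, and that
every non-zero element of $\widetilde A=A+\C1$ generates $B^\infty$ as an
ideal. If positive elements $a_n\in B$ represent a non-zero element of
$\widetilde A$, it follows that
\begin{equation}\label{full}
\liminf_n\ \min_{\tau\in T(B)}\tau(a_n)>0.
\end{equation}
In our applications $B=M_2(B')$, and $A$ is a simple unital subalgebra of
the upper left corner $(B')^\infty$. Then $\widetilde A=A\oplus\C$, and
the assumptions hold.
\end{NN}

\begin{lem}\label{cp}
Let $\mu:\widetilde A\to M_n(J)$ be completely positive. For every
separable unital $C^*$-subalgebra $S\subset q^{-1}(\widetilde A)$, there
is a row $x\in M_{1,n}(J)$ such that $x^*sx=\mu(q(s))$ for all $s\in S$.
\end{lem}

\begin{proof}
Call $\mu$ \emph{realizable} if the conclusion holds for all $S$. By the
diagonal argument, it suffices to solve the equations approximately on
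finite sets, with $x\in M_{1,n}(B_\infty)$. Here the equation for $s=1$
bounds $x$, and forces an exact solution to have entries in $J$. In
particular, point-norm limits of realizable maps are realizable.

Sums of realizable maps are realizable. Indeed, let $x$ realize $\mu$ on
$S$, and let $y$ realize $\mu'$ on the algebra generated by $S$ and the
entries of $x$. For $s\in S$ we have $y^*sxx^*s^*y=\mu'(0)=0$. Hence
$y^*sx=0$, and $x+y$ realizes $\mu+\mu'$ on $S$.

We show next that $\omega(\,\cdot\,)e$ is realizable when $\omega$ is a
pure state of $\widetilde A$ and $e\in J$ is a positive contraction. Fix a
finite set $\cF\subset q^{-1}(\widetilde A)$ and $0<\delta<1$, and take
$f$ as in \ref{quoted}(c) for the pure state $\omega\circ q$. Represent
$e$ and $f$ by positive contractions $e_m$ and $f_m$, and put
$g(t)=(t-\frac12)_+$. Since $\omega(q(f))=1$, we have $q(g(f))\ne0$. So,
by \eqref{full}, $d_\tau(g(f_m))$ is bounded away from zero, uniformly in
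$\tau$ and large $m$. On the other hand,
$d_\tau((e_m-\delta)_+)\le\tau(e_m)/\delta\to0$ uniformly. By
\ref{quoted}(a), for large $m$ there are $z_m\in B$ with
\[
\|z_m^*g(f_m)z_m-e_m\|<2\delta.
\]
Put $w_m=k(f_m)z_m$, where $k(t)=g(t)^{1/2}/t$ and $k(0)=0$. Since
$k^2\le4g$, these define $w\in B_\infty$ with $\|w\|^2\le12$. The element
$y=fw$ satisfies
\[
\|y^*y-e\|\le2\delta,\qquad
\|y^*sy-\omega(q(s))y^*y\|\le12\delta\qquad(s\in\cF).
\]
Thus $\omega(\,\cdot\,)e$ is realizable. By the Krein--Milman theorem, the
same holds for every state $\omega$.

Now let $a_1,\dots,a_d\in\widetilde A$ have lifts $s_1,\dots,s_d$, and let
$c_1,\dots,c_d\in M_{1,n}(J)$. If $y$ realizes $\omega(\,\cdot\,)e$ on
$C^*(S,s_1,\dots,s_d)$, then $\sum_ks_kyc_k$ realizes
$a\mapsto\sum_{k,l}\omega(a_k^*aa_l)c_k^*ec_l$ on $S$. Letting $e$ run
through an approximate unit of $J$, we see that
\begin{equation}\label{elem}
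a\longmapsto\sum_{k,l}\omega(a_k^*aa_l)\,c_k^*c_l
\end{equation}
is realizable.

Finally, by amenability, $\mu$ is a point-norm limit of maps
$\beta\circ\alpha$, with $\alpha:\widetilde A\to M_d$ and
$\beta:M_d\to M_n(J)$ completely positive. Decomposing a Stinespring
dilation into cyclic representations shows that $\alpha$ is a limit of
finite sums of maps $a\mapsto(\omega(a_k^*aa_l))_{k,l}$. Taking the square
root of the positive matrix $(\beta(e_{kl}))_{k,l}$, where the $e_{kl}$
are matrix units, gives finitely many rows $c_{ik}\in M_{1,n}(J)$ with
$\beta(e_{kl})=\sum_ic_{ik}^*c_{il}$. Hence $\mu$ is a limit of sums of
maps \eqref{elem}.
\end{proof}

\begin{df}\label{E}
Call a separable unital $C^*$-subalgebra $S\subset B_\infty$
\emph{admissible} if $q(S)=\widetilde A$. Every separable subset of
$q^{-1}(\widetilde A)$ lies in an admissible subalgebra. Given such an
$S$, put $I=S\cap J$ and $Y=I\oplus\ell^2(I)$. Given also a homomorphism
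$\sigma:A\to\cL(\ell^2(I))$, extend it unitally to $\widetilde A$, and
define $\lambda:S\to\cL(Y)$ by $\lambda(s)=s\oplus\sigma(q(s))$. Put
\[
E_\sigma=\{(q(s),\lambda(s)+k):s\in S,\ k\in\cK(Y)\}
\subset\widetilde A\oplus\cL(Y).
\]
This \CA\ is an extension of $\widetilde A$ by $\cK(Y)$.
\end{df}

\begin{thm}\label{absorb}
There is a unital homomorphism $\Theta:E_\sigma\to B_\infty$ which maps
the ideal $\cK(Y)$ into $J$ and satisfies $\Theta(q(s),\lambda(s))=s$ for
all $s\in S$.
\end{thm}

\begin{proof}
Let $(\xi_i)$ be a dense sequence in $\ell^2(I)$. Apply Lemma \ref{cp} to
the maps $a\mapsto(\langle\xi_i,\sigma(a)\xi_j\rangle)_{i,j\le n}$. The
diagonal argument then gives $x_1,x_2,\ldots\in J$ with
$x_i^*sx_j=\langle\xi_i,\sigma(q(s))\xi_j\rangle$ for all $i,j$ and
$s\in S$. Taking $s=1$, we see that $\xi_i\mapsto x_i$ extends to a linear
isometry $T:\ell^2(I)\to J$, and
\[
T(\xi)^*sT(\eta)=\langle\xi,\sigma(q(s))\eta\rangle
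\qquad(\xi,\eta\in\ell^2(I),\ s\in S).
\]
If $z=sT(\xi)-T(\sigma(q(s))\xi)$, then expanding with this formula gives
$z^*z=0$. So $sT(\xi)=T(\sigma(q(s))\xi)$, and in particular $IT(\xi)=0$.
Consequently the map $V:Y\to J$, $V(b\oplus\xi)=b+T(\xi)$, satisfies
\[
V(y)^*V(y')=\langle y,y'\rangle,\qquad sV(y)=V(\lambda(s)y).
\]

As for any map preserving inner products, there is a homomorphism
$\Theta_0:\cK(Y)\to J$ sending the operator $y\langle y',\cdot\,\rangle$
to $V(y)V(y')^*$. We have $\Theta_0(\lambda(s)k)=s\Theta_0(k)$. For
$b,c\in I$, the operator $\lambda(bc^*)$ is
$(b\oplus0)\langle c\oplus0,\cdot\,\rangle$, so $\Theta_0\circ\lambda$ is
the identity on $I$. The formula
\[
\Theta(q(s),\lambda(s)+k)=s+\Theta_0(k)
\]
is therefore well defined, and it defines a homomorphism.
\end{proof}

\section{Uniqueness and Existence Theorems for lifts}

We keep the assumptions of \ref{standing} and put $P=q^{-1}(A)$. A
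\emph{lift} is a homomorphism $\phi:A\to P$ with $q\circ\phi=\id_A$.

\begin{thm}\label{luniq}
Two lifts $\phi$ and $\psi$ with $[\phi,\psi]=0$ in $KK(A,J)$ are
conjugate by a unitary of $B_\infty$. This applies in particular if
$[\phi]=[\psi]$ in $KK(A,P)$.
\end{thm}

\begin{proof}
Choose an admissible $S$ which contains $\phi(A)$ and $\psi(A)$ and is so
large that $[\phi,\psi]=0$ in $KK(A,I)$. Take $\sigma$ and $u_n$ from
\ref{kk}(e). In $E_\sigma$, conjugation by the unitaries $(1,u_n)$ carries
$(a,\lambda(\phi(a)))$ to $(a,\lambda(\psi(a)))$ in the limit. Applying
$\Theta$, we find that $\phi$ and $\psi$ are approximately unitarily
equivalent in $B_\infty$. The diagonal argument makes them unitarily
equivalent.

For the last assertion, $KK(A,J)\to KK(A,P)$ is injective, because $\phi$
splits $P\to A$.
\end{proof}

\begin{thm}\label{lexist}
Every $\xi\in KK(A,P)$ with $q_*\xi=[\id_A]$ is the class of a lift.
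\end{thm}

\begin{proof}
Choose an admissible $S$ such that $\xi$ comes from $KK(A,S\cap P)$. Take
$\sigma$ and $\Phi$ from \ref{kk}(c) for the extension
$0\to I\to S\cap P\to A\to0$. Then $(a,\Phi(a))\in E_\sigma$, and
$\phi(a)=\Theta(a,\Phi(a))$ is a lift.

By exactness, $\xi-[\phi]$ comes from $KK(A,J)$. Enlarge $S$ so that it
contains $\phi(A)$ and $\xi-[\phi]$ comes from some $z\in KK(A,I)$. Write
$z=[\sigma_1,\sigma_0]$ with $\sigma_0,\sigma_1:A\to\cL(\ell^2(I))$, and
define
\[
\Phi_i:A\to E_{\sigma_0},\qquad
\Phi_i(a)=(a,\phi(a)\oplus\sigma_i(a))\qquad(i=0,1).
\]
The class $[\Phi_1,\Phi_0]\in KK(A,\cK(Y))$ is the image of $z$ under the
corner embedding $\lambda|_I$. Let $\Theta$ be given by Theorem
\ref{absorb} for $\sigma_0$. It is the identity on this corner, and
$\Theta\circ\Phi_0=\phi$. Hence $\psi=\Theta\circ\Phi_1$ is a lift, and
$[\psi,\phi]$ is the image of $z$ in $KK(A,J)$. Thus $[\psi]=\xi$.
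\end{proof}

\section{The range of the invariant}

\begin{NN}\label{data}
A \emph{weakly unperforated Elliott invariant} is a tuple
$(G,G_+,u,K,\Delta,\rho)$ of the following kind. The groups $G$ and $K$
are countable and abelian, $\Delta$ is a non-empty metrizable Choquet
simplex, $\rho:G\to\Aff(\Delta)$ is a homomorphism with $\rho(u)=1$, and
$G_+$ consists of $0$ and the $g$ with $\rho(g)$ strictly positive. Fix
such a tuple and put $L=\ker\rho$.

Let $H$ be generated by $\rho(G)$ and a dense sequence in $\Aff(\Delta)$
which is rationally independent modulo the rational span of $\rho(G)$.
Then $H/\rho(G)$ is non-zero and torsion free. Let
$F=\overline{\bigcup_nF_n}$ be given by \ref{quoted}(e), with $F_n$ finite
dimensional and the inclusions unital. By passing to a subsequence we can
make all multiplicities of $F_n\subset F_{n+1}$ as large as we wish. Let
$G_n\subset K_0(F_n)$ be the preimage of $\rho(G)$. Then $K_0(F_n)/G_n$ is
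free, and we may assume that it is non-zero.

Choose homomorphisms $\lambda_n:G_n\to G$ lifting the maps
$G_n\to\rho(G)$. We omit the connecting maps $G_n\to G_{n+1}$ from the
notation. Since $G_n$ is a direct summand of $K_0(F_n)$, the map
$\lambda_n-\lambda_{n+1}:G_n\to L$ extends to $c_n:K_0(F_n)\to L$.

There is a separable commutative algebra $C_0(X_0)$ with $K$-groups $L$
and $K$ (see the proof of \cite[23.10.3]{Bla}). Let $X$ be the one-point
compactification of $X_0\times\mathbb R^2$, with base point $x_0=\infty$.
It is path connected, $K^0(X)=\Z\oplus L$, and $K^1(X)=K$. Every element
of $L$ is the reduced class $[V]^\sim$ of a vector bundle $V$ over $X$.
\end{NN}

\begin{df}\label{block}
All representations in this section are unital and finite dimensional, and
$k\alpha$ denotes the sum of $k$ copies of $\alpha$. A representation
$\beta$ of $F_n$ is determined up to equivalence by its class
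$[\beta]\in\Hom(K_0(F_n),\Z)$. A \emph{block over $F_n$} is given by

(i) representations $\beta_{j,0},\beta_{j,1}:F_n\to M_{d_j}$,
$1\le j\le l$, such that the differences $[\beta_{j,1}]-[\beta_{j,0}]$
form a basis of the annihilator of $G_n$;

(ii) a non-zero Hermitian vector bundle $V$ over $X$ and a representation
$\chi$ of $F_n$ on $V_{x_0}$.

\noindent Data as in (i) exist because $[1_{F_n}]\in G_n$, and $l\ge1$. Put
\begin{align*}
C_n&=\Big\{(a,f)\in F_n\oplus\bigoplus_jC([0,1],M_{d_j}):
f_j(i)=\beta_{j,i}(a),\ i=0,1\Big\},\\
A_n&=\{(a,f,h)\in C_n\oplus\Gamma(\End V):h(x_0)=\chi(a)\},
\end{align*}
and let $\pi_n:A_n\to F_n$ be the quotient map. A representation of $A_n$
is \emph{basic} if it factors through $\pi_n$. Every irreducible
representation of $A_n$ is basic, or is an evaluation at a point of $X$ or
of one of the intervals.

The connecting map $K_0(F_n)\to\Z^l$ of the extension $C_n\to F_n$ is onto
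and has kernel $G_n$. Hence $C_n\in\mathcal C_0$ and $K_0(C_n)=G_n$. The
Mayer--Vietoris sequence then gives
\[
K_0(A_n)=G_n\oplus L,\qquad K_1(A_n)=K,\qquad
[1_{A_n}]=([1_{F_n}],[V]^\sim).
\]
The component in $G_n$ is induced by $\pi_n$. Those in $L$ and $K$ are
read off in $K_*(\Gamma(\End V))=K^*(X)$.
\end{df}

\begin{lem}\label{htpy}
Every representation of $A_n$ is homotopic to a basic one. If two
representations $\alpha$ and $\alpha'$ agree on $K_0(A_n)$, then
$\alpha\oplus\eta$ and $\alpha'\oplus\eta$ are homotopic for some basic
$\eta$.
\end{lem}

\begin{proof}
Equivalent representations are homotopic, and a point evaluation can be
moved along a path to an endpoint or to $x_0$. This proves the first
assertion, so we may take $\alpha$ and $\alpha'$ to be basic. Then
$[\alpha]-[\alpha']$ annihilates $G_n$. Hence $\alpha\oplus\eta$ is
equivalent to $\alpha'\oplus\eta'$, where $\eta$ is a sum of
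representations $\beta_{j,i}$ and $\eta'$ is the corresponding sum of the
$\beta_{j,1-i}$. Moving along the intervals joins $\eta'$ to $\eta$.
\end{proof}

\begin{NN}\label{step}
Let a block $A_n$ and a finite set $\cF_n\subset A_n$ be given. We
construct a block $A_{n+1}$ and a unital embedding
$\phi_n:A_n\to A_{n+1}$, one component at a time.

\emph{The component in $F_{n+1}$.} Choose a representation $\zeta$ of
$A_n$ which contains every irreducible basic representation and preserves
the norm of each element of $\cF_n$. Let $\zeta_0$ be basic and homotopic
to $\zeta$. Passing to a later $F_{n+1}$, we may assume that the
restriction to $F_n$ of each irreducible representation of $F_{n+1}$
contains $2^n\zeta_0$. In each of them replace one copy of $\zeta_0$ by
$\zeta$. This gives a unital homomorphism $\psi:A_n\to F_{n+1}$, homotopic
to $\pi_n$, with
\begin{equation}\label{close}
\|\sigma\circ\psi-\sigma\circ\pi_n\|\le2^{1-n}
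\qquad(\sigma\in T(F_{n+1})).
\end{equation}
Let $\nu$ be a faithful representation of $F_{n+1}$ and put
$\Psi=\nu\circ\psi$. Every basic representation is contained in a multiple
of $\Psi$.

\emph{The components on the intervals.} Start with any representations
$\beta'_{j,i}$ as in \ref{block}(i) for $F_{n+1}$. We are free to add the
same multiple of $\nu$ to $\beta'_{j,0}$ and $\beta'_{j,1}$. The
representations $\beta'_{j,0}\circ\psi$ and $\beta'_{j,1}\circ\psi$ agree
on $K_0(A_n)$. So, by Lemma \ref{htpy}, after such an addition they are
joined by a path.

We make two more additions to this path, each time adding the matching
multiple of $\nu$ to $\beta'_{j,0}$ and $\beta'_{j,1}$. A large multiple
of $\Psi$ contains the sum of all the representations $\beta_{j',0}$ of
$A_n$. It is therefore the base point of a loop whose values contain all
evaluations on the intervals of $A_n$. Add this loop as a direct summand.
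Then add a constant multiple of $\Psi$ which takes up at least the
fraction $1-2^{-n}$ of the total dimension. The resulting path is the
$j$-th interval component of $\phi_n$.

\emph{The component on $X$.} Let $\alpha_i$ be the irreducible
representations of $F_n$, and let $e_i\in K_0(F_n)$ be the classes of the
corresponding minimal projections. Choose bundles $W_i$ with
$[W_i]^\sim=c_n(e_i)$, and consider the continuous field of representations
\[
(a,f,h)\longmapsto h(x)\oplus\bigoplus_i\alpha_i(a)\otimes1_{(W_i)_x}
\qquad(x\in X).
\]
It is basic at $x_0$. By adding a constant representation on a trivial
bundle we obtain a field $\mu_x$ whose value at $x_0$ can be identified
with $k\Psi$ for some $k$. The component of $\phi_n$ on $X$ is
\begin{equation}\label{field}
\phi_{n,x}=\mu_x\oplus2^nk\Psi.
\end{equation}
The bundle $V'$ on which it acts, together with $\chi'=(2^n+1)k\nu$,
completes the data for $A_{n+1}$.

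The boundary conditions hold by construction. Every irreducible
representation of $A_n$ occurs in some component, so $\phi_n$ is
injective. We record three further properties.

(1) $\pi_{n+1}\circ\phi_n=\psi$.

(2) If $\alpha$ is an irreducible representation of $A_{n+1}$, then
$\alpha\circ\phi_n$ has a direct summand which factors through $\psi$ and
a representation of $F_{n+1}$, and which takes up at least the fraction
$1-2^{-n}$ of its dimension.

(3) The map $\phi_n$ induces $(g,y)\mapsto(g,y+c_n(g))$ on $G_n\oplus L$,
and the identity on $K$. Indeed, the summand $h(x)$ gives the identity on
$L$ and $K$, the $W_i$ contribute $c_n(g)$, and constant summands
contribute to neither group.
\end{NN}

\begin{thm}\label{range}
Every weakly unperforated Elliott invariant is isomorphic to $\Ell(A)$ for
an algebra $A\in\cS$ which satisfies the UCT, is an inductive limit of
subhomogeneous algebras with injective connecting maps, and has
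$A\otimes U\in\mathcal B_0$ for every infinite dimensional UHF-algebra $U$.
\end{thm}

\begin{proof}
Let $A_1$ be a block with $[V]^\sim=u-\lambda_1([1_{F_1}])$. (Trivial
summands may be added to $V$ to allow for a representation $\chi$.)
Iterate \ref{step}, choosing the sets $\cF_n$ increasing and with dense
union in $A'=\varinjlim A_n$. The algebra $A'$ is amenable and satisfies
the UCT, being an inductive limit of type I algebras.

\emph{Simplicity.} By (2), every irreducible representation of $A_{n+1}$
contains $\zeta$ when restricted to $A_n$, and so preserves the norms of
the elements of $\cF_n$. Hence every non-zero quotient map of $A'$
preserves norms on a dense set, and $A'$ is simple.

\emph{$K$-theory.} By (3), $K_1(A')=K$, and the maps
$(g,y)\mapsto\lambda_n(g)+y$ define a homomorphism $K_0(A')\to G$ taking
$[1]$ to $u$. It is the identity on $L$, and induces the isomorphism
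$\varinjlim G_n\to\rho(G)$ on the quotients. So it is an isomorphism.

\emph{Traces.} By (1) and \eqref{close},
\begin{equation}\label{close2}
\|\sigma\circ\pi_m|_{A_n}-\sigma\circ\pi_n\|\le2^{2-n}
\qquad(m\ge n,\ \sigma\in T(F_m)).
\end{equation}
Hence $\Lambda(\sigma)=\lim_m\sigma\circ\pi_m$ defines a continuous affine
map $\Lambda:\Delta=T(F)\to T(A')$, with
$\|\Lambda(\sigma)|_{A_n}-\sigma\circ\pi_n\|\le2^{2-n}$. Since the $\pi_n$
are onto, $\Lambda$ is injective.

Let $\tau\in T(A')$. The extreme traces of $A_{m+1}$ come from its
irreducible representations. So (2), \eqref{close} and the Krein--Milman
theorem give $\sigma_m\in T(F_m)$ with
$\|\tau|_{A_m}-\sigma_m\circ\pi_m\|\le2^{2-m}$. Let $\sigma\in T(F)$ be a
cluster point of $(\sigma_m)$. By \eqref{close2},
$\|\tau|_{A_n}-\sigma\circ\pi_n\|\le2^{2-n}$ for all $n$, and so
$\tau=\Lambda(\sigma)$. Thus $\Lambda$ is an affine homeomorphism. The
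value of $\Lambda(\sigma)$ on $(g,y)\in K_0(A_n)$ is
$\sigma(g)=\rho(\lambda_n(g)+y)(\sigma)$, so the pairing is the prescribed
one.

Put $A=A'\otimes\cZ$. It has the same $K$-groups, traces and pairing as
$A'$, and its positive cone is $G_+$ by \ref{quoted}(a). It is again an
inductive limit of subhomogeneous algebras with injective maps.

\emph{Tracial approximation.} We have $A\otimes U\cong A'\otimes U\in\cS$.
Let a finite set, a tolerance and a non-zero positive contraction $b$ be
given as in Definition \ref{B0}. We may assume that the finite set lies in
$A_n\otimes M_d$, where $U=M_d\otimes M_m\otimes U'$,
$1/m<\min_\tau\tau(b)$ and $2\le m\le2^n$. Let $\cF\subset A_n$ consist of
the matrix entries of its elements and their adjoints, and let $\ep>0$.

We use the notation of \eqref{field}. Since $(m-1)(2^n+1)\le m2^n$, there
is a path of isometries
\[
w_s:(V'_{x_0})^{m-1}\to(V'_{x_0})^m\qquad(0\le s\le1)
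\]
intertwining $(m-1)\phi_{n,x_0}$ with $m\phi_{n,x_0}$, such that $w_0$ is
the standard inclusion and $w_1$ has range in the constant summand
$m2^nk\Psi$. Trivialize the bundle of $\mu$ on a neighborhood $O$ of $x_0$
so small that $\|\mu_x(a)-\mu_{x_0}(a)\|<\ep$ for $x\in O$ and $a\in\cF$.
Choose a continuous $s:X\to[0,1]$ with $s(x_0)=0$ and $s=1$ outside a
compact subset of $O$. Then $v_x=w_{s(x)}$ is a continuous field of
isometries $(V'_{x_0})^{m-1}\to(V'_x)^m$ over all of $X$, and
\[
\|(\phi_{n,x}(a)\otimes1_m)v_x-v_x(\phi_{n,x_0}(a)\otimes1_{m-1})\|\le\ep
\qquad(a\in\cF,\ x\in X).
\]
Define an embedding
\[
\jmath:M_{m-1}(C_{n+1})\to M_m(A_{n+1}),\qquad
\jmath(c)=(c\oplus0,\ x\mapsto v_x\chi'(c)v_x^*),
\]
where $\chi'$ is applied entrywise to the component of $c$ in $F_{n+1}$.
Put $p=\jmath(1)$. If $a\in\cF$ and $c$ is the image of $\phi_n(a)$ in
$C_{n+1}$, then both $(\phi_n(a)\otimes1_m)p$ and $p(\phi_n(a)\otimes1_m)$
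are within $\ep$ of $\jmath(c\otimes1_{m-1})$. The projection $1-p$ has
normalized trace $1/m$ in every irreducible representation, so
$1-p\lesssim b$ by \ref{quoted}(a). For small $\ep$, the subalgebra
$\jmath(M_{m-1}(C_{n+1}))\otimes M_d\in\mathcal C_0$ is therefore as
required in Definition \ref{B0}.
\end{proof}

\begin{rem}
In the notation of \cite{GLN}, the algebra $A$ belongs to
$\mathcal N_0^{\cZ}$. Our inductive system is not the one constructed
there, which uses a sequence of finite complexes in place of the single
space $X$. The limits are isomorphic by Theorem \ref{iso}.
\end{rem}

\section{An Existence Theorem for homomorphisms}

\begin{thm}\label{exist}
Let $A,B\in\cS$, and suppose that $A$ satisfies the UCT. Then every
homomorphism $(\kappa_0,\kappa_1,\gamma):\Ell(A)\to\Ell(B)$ is induced by
a unital homomorphism $A\to B$.
\end{thm}

\begin{proof}
Let $\kappa\in KK(A,B)$ induce $\kappa_0$ and $\kappa_1$. Theorem
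\ref{texist}, applied to $B_0$, gives a unital homomorphism
$\theta:A\to\overline B_0\subset N$ inducing $\gamma$. Since $\gamma$ is
compatible with $\kappa_0$, Proposition \ref{KN} shows that
\begin{equation}\label{compat}
[\theta]\text{ is the image of }\kappa\text{ in }KK(A,N).
\end{equation}

Put $B'=M_2(B)$ and $N'=M_2(N)$, and regard $B$ and $N$ as their upper
left corners. Since $A$ is simple, we may identify it with
$\theta(A)\subset N'\subset(B')^\infty$. We are then in the situation of
\ref{standing}. Put $P=q^{-1}(A)\subset B'_\infty$ and
\begin{align*}
D&=\{(f,b)\in C([0,1],N')\oplus B':f(0)\in A,\ f(1)=b\},\\
D_\infty&=\{(f,b)\in C([0,1],(B')^\infty)\oplus B'_\infty:
f(0)\in A,\ f(1)=q(b)\}.
\end{align*}
Then $D\subset D_\infty$. We also regard $P$ as the subalgebra of
$D_\infty$ on which $f$ is constant.

The map $(f,b)\mapsto(f(0),b)$ gives an extension
\[
0\to C_0((0,1),N')\to D\to A\oplus B'\to0.
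\]
Its connecting map $KK(A,A)\oplus KK(A,B')\to KK(A,N')$ is, up to sign,
the difference of the maps induced by the two inclusions. By
\eqref{compat}, some $\eta\in KK(A,D)$ maps to $([\id_A],\kappa)$.

Both $P$ and $D_\infty$ contain $J_{B'}$ as an ideal. The induced map on
the quotients is the inclusion of $A$, as constant paths, in
$\{f\in C([0,1],(B')^\infty):f(0)\in A\}$, and this is a homotopy
equivalence. By the five lemma,
\[
KK(A,P)\longrightarrow KK(A,D_\infty)
\]
is an isomorphism. Let $\xi\in KK(A,P)$ be the unique element with the
same image as $\eta$. Then $q_*\xi=[\id_A]$, and $\xi$ and $\kappa$ have
the same image in $KK(A,B'_\infty)$.

Each reindexing $r^*$ acts on $D_\infty$, maps $P$ into itself, and fixes
$D$ pointwise. It therefore fixes the image of $\eta$, and so, by
uniqueness, it fixes $\xi$.

By Theorem \ref{lexist}, $\xi$ is the class of a lift $\psi:A\to P$. Each
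$r^*\circ\psi$ is a lift with the same class, and is conjugate to $\psi$
by Theorem \ref{luniq}. By Lemma \ref{reindex}, $\psi$ is conjugate to a
homomorphism $\phi:A\to B'$.

The map $K_*(B')\to K_*(B'_\infty)$ is injective, since an equivalence of
projections or a homotopy of unitaries over $B'_\infty$ yields one over
$B'$ at any late coordinate. Hence $\phi$ induces $\kappa_0$ and
$\kappa_1$. It has the same traces as $\theta$, because $q\circ\phi$ is
conjugate to $\theta$. Finally $[\phi(1)]=[1_B]$. By \ref{quoted}(a),
conjugation by a partial isometry turns $\phi$ into a unital homomorphism
$A\to B$ with the required invariant.
\end{proof}

\section{The isomorphism theorem}

\begin{thm}[Schafhauser \cite{Sch3}]\label{rigid}
Let $A,B\in\cS$, and let $\phi:A\to B$ be a unital homomorphism which is a
$KK$-equivalence and induces a bijection on traces. Then $\phi$ is
approximately unitarily equivalent to an isomorphism.
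\end{thm}

\begin{proof}
Regard $\phi$ as an inclusion, and let $\gamma:T(A)\to T(B)$ be the
inverse of restriction. We first construct a unital homomorphism
$\psi:B\to A_\infty$ such that $\psi(a)=a$ for $a\in A$ and $q\circ\psi$
induces $\gamma$.

By Theorem \ref{texist}, some unital $\theta:B\to A^\infty$ induces
$\gamma$. By Lemma \ref{tuniq}, we may conjugate it so that $\theta(a)=a$
for $a\in A$. Use $\theta$ to identify $B$ with a subalgebra of the upper
left corner of $M_2(A)^\infty$, and put
$P=q^{-1}(B)\subset M_2(A)_\infty$. The corner embedding $j:A\to P$ by
constant sequences satisfies $q\circ j=\phi$. As $\phi$ is a
$KK$-equivalence, there is $\xi\in KK(B,P)$ with $\phi^*\xi=[j]$, and
$q_*\xi=[\id_B]$. Theorem \ref{lexist} gives a lift $\psi:B\to P$ of class
$\xi$.

Now $\psi|_A$ and $j$ agree modulo $J=J_{M_2(A)}$ and have the same class
in $KK(A,P)$. Since $\psi$ splits $P\to B$, the map $KK(A,J)\to KK(A,P)$
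is injective, and so $[\psi|_A,j]=0$. By Theorem \ref{luniq}, after
conjugating $\psi$ we have $\psi|_A=j$. In particular $\psi(1)=1\oplus0$,
and $\psi$ is as required.

Next regard $\psi$ as a map into $B_\infty\supset A_\infty$, and let
$\iota:B\to B_\infty$ be the inclusion. Both $q\circ\psi$ and
$q\circ\iota$ induce the identity of $T(B)$. Lemma \ref{tuniq} gives a
unitary $u$ conjugating the first to the second, and $u$ commutes with
$A$. By Lemma \ref{comm}, it lifts to a unitary $v\in B_\infty\cap A'$.
The maps $\Ad v\circ\psi$ and $\iota$ agree modulo $J_B$ and coincide on
$A$. Thus
\[
\phi^*[\Ad v\circ\psi,\iota]=0,\qquad\text{and hence}\qquad
[\Ad v\circ\psi,\iota]=0\ \text{ in }KK(B,J_B).
\]
By Theorem \ref{luniq}, the two maps are conjugate in $M_2(B)_\infty$. The
conjugating unitary commutes with $1\oplus0$, so they are conjugate in
$B_\infty$.

We obtain a unitary $w\in B_\infty$ with $w^*bw=\psi(b)$ for all $b\in B$.
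Then $w$ commutes with $A$ and $w^*Bw\subset A_\infty$. Lift $w$ to a
sequence of unitaries and apply \ref{quoted}(d).
\end{proof}

\begin{thm}\label{iso}
Let $A,B\in\cS$ satisfy the UCT. Then every isomorphism
$\Ell(A)\cong\Ell(B)$ is induced by an isomorphism $A\cong B$.
\end{thm}

\begin{proof}
By Theorem \ref{exist}, it is induced by a unital homomorphism $\phi$,
which is a $KK$-equivalence by \ref{kk}(d). Apply Theorem \ref{rigid}, and
note that approximately unitarily equivalent maps agree on $K$-theory and
traces.
\end{proof}

\begin{cor}[{\cite[Theorem 21.10 and Corollary 21.11]{GLN}}]\label{gln}
Let $A_1,B_1\in\mathcal B_0$ be unital separable simple amenable \CA s
satisfying the UCT. Let $U_1$ and $U_2$ be UHF-algebras of infinite type,
and put $A=A_1\otimes U_1$ and $B=B_1\otimes U_2$. Then every isomorphism
$\Ell(A)\cong\Ell(B)$ is induced by an isomorphism $A\cong B$, and every
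homomorphism $\Ell(A)\to\Ell(B)$ is induced by a unital homomorphism
$A\to B$.
\end{cor}

\begin{proof}
For $C$ and $p$ as in Definition \ref{B0}, extend a tracial state of $C$
to a state $\omega$ of $pA_1p$. As $\cF$ increases and $\ep\to0$, any
cluster point of the states $x\mapsto\omega(pxp)$ is a tracial state of
$A_1$. Hence $T(A)\ne\emptyset$. The algebra $A$ is unital, separable,
simple and amenable, satisfies the UCT, and is $\cZ$-stable because $U_1$
is. So $A\in\cS$, and likewise $B\in\cS$. Apply Theorems \ref{iso} and
\ref{exist}.
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{AAP} C. A. Akemann, J. Anderson and G. K. Pedersen,
\emph{Excising states of $C^*$-algebras}, Canad. J. Math. \textbf{38}
(1986).

\bibitem{Btr} B. Blackadar, \emph{Traces on simple AF $C^*$-algebras},
J. Funct. Anal. \textbf{38} (1980).

\bibitem{Bla} B. Blackadar, \emph{$K$-theory for operator algebras},
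2nd ed., Cambridge University Press, 1998.

\bibitem{TC} J. R. Carri\'on, J. Castillejos, S. Evington, J. Gabe,
C. Schafhauser, A. Tikuisis and S. White, \emph{Tracially complete
$C^*$-algebras}, arXiv:2310.20594.

\bibitem{CGSTW} J. R. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and
S. White, \emph{Classifying $^*$-homomorphisms I: Unital simple nuclear
$C^*$-algebras}, arXiv:2307.06480.

\bibitem{CETW} J. Castillejos, S. Evington, A. Tikuisis and S. White,
\emph{Classifying maps into uniform tracial sequence algebras},
M\"unster J. Math. \textbf{14} (2021).

\bibitem{CETWW} J. Castillejos, S. Evington, A. Tikuisis, S. White and
W. Winter, \emph{Nuclear dimension of simple $C^*$-algebras},
Invent. Math. \textbf{224} (2021).

\bibitem{Con} A. Connes, \emph{Classification of injective factors},
Ann. of Math. \textbf{104} (1976).

\bibitem{DE} M. Dadarlat and S. Eilers, \emph{Asymptotic unitary
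equivalence in $KK$-theory}, $K$-Theory \textbf{23} (2001).

\bibitem{EHS} E. G. Effros, D. E. Handelman and C.-L. Shen,
\emph{Dimension groups and their affine representations}, Amer. J. Math.
\textbf{102} (1980).

\bibitem{Ell} G. A. Elliott, \emph{An invariant for simple
$C^*$-algebras}, Canadian Mathematical Society 1945--1995, Vol. 3, 1996.

\bibitem{EK} G. A. Elliott and D. Kucerovsky, \emph{An abstract
Voiculescu--Brown--Douglas--Fillmore absorption theorem}, Pacific J. Math.
\textbf{198} (2001).

\bibitem{ET} S. Evington and A. Tikuisis, \emph{The real and stable rank
of tracially complete $C^*$-algebras}, arXiv:2604.24206.

\bibitem{Gabe} J. Gabe, \emph{A new proof of Kirchberg's
$\mathcal O_2$-stable classification}, J. Reine Angew. Math. \textbf{761}
(2020).

\bibitem{GLN} G. Gong, H. Lin and Z. Niu, \emph{A classification of finite
simple amenable $\cZ$-stable $C^*$-algebras, I: $C^*$-algebras with
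generalized tracial rank one}, arXiv:1812.11590.

\bibitem{HW} S. Hua and S. White, \emph{Uniqueness for embeddings of
nuclear $C^*$-algebras into type II$_1$ factors}, arXiv:2601.08779.

\bibitem{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless
$C^*$-algebra}, Amer. J. Math. \textbf{121} (1999).

\bibitem{KR} E. Kirchberg and M. R{\o}rdam, \emph{Central sequence
$C^*$-algebras and tensorial absorption of the Jiang--Su algebra},
J. Reine Angew. Math. \textbf{695} (2014).

\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and
$\cZ$-absorption of nuclear $C^*$-algebras}, Acta Math. \textbf{209}
(2012).

\bibitem{Oz} N. Ozawa, \emph{Dixmier approximation and symmetric
amenability for $C^*$-algebras}, J. Math. Sci. Univ. Tokyo \textbf{20}
(2013).

\bibitem{Rbook} M. R{\o}rdam, \emph{Classification of nuclear, simple
$C^*$-algebras}, Encyclopaedia Math. Sci. \textbf{126}, Springer, 2002.

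\bibitem{Ror} M. R{\o}rdam, \emph{The stable and the real rank of
$\cZ$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15} (2004).

\bibitem{RS} J. Rosenberg and C. Schochet, \emph{The K\"unneth theorem and
the universal coefficient theorem for Kasparov's generalized $K$-functor},
Duke Math. J. \textbf{55} (1987).

\bibitem{Sch1} C. Schafhauser, \emph{A new proof of the
Tikuisis--White--Winter theorem}, J. Reine Angew. Math. \textbf{759}
(2020).

\bibitem{Sch2} C. Schafhauser, \emph{Subalgebras of simple AF-algebras},
Ann. of Math. \textbf{192} (2020).

\bibitem{Sch3} C. Schafhauser, \emph{$KK$-rigidity of simple nuclear
$C^*$-algebras}, arXiv:2408.02745.

\bibitem{Sz} G. Szab\'o, \emph{The uniqueness theorem for Kasparov
theory}, arXiv:2601.23029.

\bibitem{Act} \emph{A classification theorem for amenable, strongly outer
actions}, preprint, arXiv:2612.11494.

\end{thebibliography}
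}
\end{document}
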